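\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks

\begin{document}
\title{Zero counts via perturbation theory: large deviations for stationary Gaussian processes and Kac polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N(T)$ be the number of zeros in $[0,T)$ of a Gaussian moving average with an analytic, exponentially decaying kernel. We prove that $N(T)/T$ satisfies a large deviation principle whose rate function is real analytic and strictly convex on $(0,\infty)$. The growth rate of $\EE e^{\lambda N(T)}$ is identified through the leading eigenvalue of a holomorphic family of matrices, to which perturbation theory applies at every real $\lambda$. The large deviation principle extends to band-limited processes, including the sinc process. As an application, we prove the large deviation law predicted by Schehr and Majumdar for the number of real roots of Kac polynomials, with an explicit and universal rate function. The lower tail is obtained for all centred coefficients with an exponential moment, and both tails if the coefficients also have a bounded density.
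\end{abstract}

\section{Introduction}
\subsection{Zeros of stationary Gaussian processes}
Let $W$ be a two-sided Brownian motion and $h\colon\R\to\R$. Consider the moving average process
\[
X(t):=\int_\R h(t-s)\dd W(s),\qquad t\in\R.
\]
Unless stated otherwise, we assume that for some $a,b,C>0$
\begin{equation}\tag{H}
h\not\equiv0\text{ is holomorphic in }\{|\Im t|<3a\}\text{, and there } |h(t)|\le Ce^{-b|\Re t|}.
\end{equation}
For $h(t)=e^{-t^2}$ the zeros of $X$ are distributed as the real zeros of the Weyl series $\sum\zeta_kt^k/\sqrt{k!}$ with i.i.d.\ standard normal $\zeta_k$. The kernel $h(t)=\exp(dt/4-e^t)$ gives the correlation function $\cosh(t/2)^{-d/2}$. This process describes, in logarithmic time, the solution at a fixed point of the heat equation in $\R^d$ started from white noise.

Let $N(T)$ be the number of zeros of $X$ in $[0,T)$. Our subject is the behaviour of
\begin{equation}\label{eq:problem}
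\PP\big(N(T)\approx xT\big)\qquad\text{and}\qquad \EE e^{\lambda N(T)},\qquad\text{for }T\to\infty.
\end{equation}
The event $N(T)=0$ is the persistence event, see \cite{BMS,FFM}. Majumdar and Bray \cite{MB} introduced the decay rate of $\EE e^{\lambda N(T)}$, $\lambda<0$, as the partial survival exponent and expanded it formally around $\lambda=0$. Schehr and Majumdar \cite{SM1,SM2} predicted a large deviation law for the zeros of the heat equation and of random polynomials, on the basis of approximations and simulations.

On the rigorous side, the central limit theorem goes back to \cite{Cuzick}, and the asymptotics of each fixed cumulant were found in \cite{Gass}. The closest work is that of Basu, Dembo, Feldheim and Zeitouni \cite{BDFZ}, who showed that deviations of order $T$ are exponentially unlikely if the covariance is integrable and the spectral measure has compact support, or exponential moments and some further regularity. See \cite{NZ} for trigonometric polynomials and \cite{FFP} for the transition to Gaussian tails. These results bound the probabilities in \eqref{eq:problem} but do not give a rate. An exact rate of $\EE e^{\lambda N(T)}$, $\lambda<0$, is known for the correlation function $1/\cosh$ \cite{PS,FTZ}, whose zeros form a Pfaffian process \cite{MS}. To our knowledge, the large deviation principle was open for smooth processes without such an exact structure. We prove it under (H), and we show that the rate function is analytic, so that there is no phase transition.

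\subsection{The eigenvalue problem}
Our starting point is the paper of Aurzada, Bothe, Druet, Kettner and Profeta \cite{ABDKP} on MA(1)-processes. There, the persistence exponent is the simple leading eigenvalue of a holomorphic family of operators, so it is analytic in the parameter by perturbation theory \cite{Kato}. The eigenvalue equation is also rewritten there in the form $\mu=\sum_k\kappa_k\mu^{-k}$.

We use the same scheme with the variable $\lambda$ in \eqref{eq:problem} as the perturbation parameter. We show that $\EE e^{\lambda N(n)}$ grows like $u^{-n}$, where $u>0$ solves
\begin{equation}\label{eq:eigen}
\sum_{n=1}^\infty u^n\kappa_n(\lambda)\,v=v
\end{equation}
for certain finite non-negative matrices $\kappa_n(\lambda)$ and a positive vector $v$.

The obstacle is that $X$ has analytic paths. Any piece of a path determines all of it, so there is no useful Markov chain. However, the \emph{number} of zeros in an interval is unchanged by small perturbations unless the path nearly touches zero. This lets us construct cut points, across which the zero counts interact only through a variable with finitely many values. The main work is to show that long stretches without cut points remain exponentially rare after tilting by $e^{\lambda N}$, however large $|\lambda|$ is. An estimate of this kind is called a mass gap in Ornstein--Zernike theory \cite{CC}. The use of stable zeros and of Jensen's formula is borrowed from \cite{NS,BDFZ,NZ}.

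\subsection{Application to Kac polynomials}
Let $R_n$ be the number of real roots of $\sum_{k=0}^n\xi_kx^k$, where the $\xi_k$ are i.i.d., centred and of unit variance. Typically $R_n\approx\frac2\pi\log n$. For coefficients with all moments, Dembo, Poonen, Shao and Zeitouni \cite{DPSZ} showed that the probability of having $o(\log n/\log\log n)$ real roots decays like a universal power of $n$. The exponent is $3/4$ \cite{PS,FTZ}. Tail bounds for $R_n$ were obtained in \cite{CN}. The prediction of \cite{SM1,SM2} is that $x\log n$ real roots occur with probability $n^{-\varphi(x)+o(1)}$ for some function $\varphi$. We prove this in the sense of large deviations and compute $\varphi$.

\medskip
The paper is organized as follows. Section~\ref{sec:main} defines the matrices in \eqref{eq:eigen} and states the main results. Section~\ref{sec:kac} treats Kac polynomials. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{thm:hol}--\ref{thm:ldp}, and Section~\ref{sec:band} deals with band-limited processes. The letters $c,C$ in estimates denote positive constants that may change from line to line.

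\section{Main results}\label{sec:main}

We call $i\in\Z$ a site and let $D_i\subset\C$ be the closed $a$-neighbourhood of $[i,i+1]$. Let $g$ be holomorphic near $D_i$ and real on the real axis. We write $N_i(g)$ for the number of its zeros in $[i,i+1)$, with multiplicity, and set
\begin{gather*}
M_i(g):=\max_{D_i}|g|,\qquad s_i(g):=\max_{[i,i+1]}|g|,\qquad \|g\|_i:=\max_{[i,i+1]}(|g|\vee|g'|),\\
m_i(g):=|g(i)|\wedge|g(i+1)|\wedge\min_{[i,i+1]}(|g|\vee|g'|),\qquad
J_i(g):=\log^+M_i(g)+\log^+\frac1{s_i(g)}.
\end{gather*}
Cauchy's estimate gives $\|g\|_i\le CM_i(g)$, and clearly $|m_i(g)-m_i(\tilde g)|\le\|g-\tilde g\|_i$. Moreover,
\begin{gather}
N_i(\tilde g)=N_i(g)\quad\text{if }\|g-\tilde g\|_i<m_i(g),\label{eq:stable}\\
N_i(g)\le CJ_i(g).\label{eq:jensen}
\end{gather}
For \eqref{eq:stable}, note that along the segment from $g$ to $\tilde g$ all zeros stay simple and avoid the endpoints. For \eqref{eq:jensen}, map $D_i$ conformally to a disc and divide by Blaschke factors. This gives $s_i\le\theta^{N_i}M_i$ with $\theta=\theta(a)<1$. If $a>1$, Jensen's formula allows $\theta=1/a$.

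Split the noise into the i.i.d.\ blocks $w_j:=(W(j+s)-W(j))_{0\le s\le1}$ in $C[0,1]$, with the supremum norm $\|\cdot\|$. Integration by parts gives $X=\sum_jH_jw_j$, where
\begin{equation}\label{eq:H}
H_jw(t):=h(t-j-1)w(1)+\int_0^1h'(t-j-s)w(s)\dd s,\qquad M_i(H_jw)\le Ce^{-b|i-j|}\|w\|.
\end{equation}
For $k\ge1$ fix a Borel map $Q_k\colon C[0,1]\to C[0,1]$ with countable range and $\|Q_kw-w\|\le e^{-bk}$. We approximate $X$ at the site $i$ by
\[
X^{i,r}:=\sum_{|j-i|<r}H_jQ_{r-|j-i|}w_j,\qquad r\in\N.
\]

Let $\gamma:=b/7$ and let $K$ be a large integer. For $z\in\Z$ let $d(i,z)$ be the distance from $z$ to $[i,i+1]$. The \emph{pattern} at $z$ is $\pi_z:=(Q_kw_{z+j})_{1\le k\le K,\,-K\le j<K}$. It takes countably many values. Let $A_z^\alpha$ be the event that $\pi_z=\alpha$ and that, for every site $i$ and $r=K+d(i,z)$,
\begin{align}
\|w_i\|&\le e^{\gamma r},\tag{C1}\\
m_i(X^{i,r})&>e^{-4\gamma r}.\tag{C2}
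\end{align}
Given a finite set $\cA$ of patterns with $\PP(A_0^\alpha)>0$ for all $\alpha\in\cA$, we call $z$ a \emph{cut point} if $A_z^\alpha$ occurs for some $\alpha\in\cA$. Let $E_n$ be the event that none of $1,\dots,n-1$ is a cut point. We define the $\cA\times\cA$ matrices
\[
\kappa_n(\lambda)_{\alpha\beta}:=\EE\big[e^{\lambda N(n)};E_n\cap A_n^\beta\,\big|\,A_0^\alpha\big],\qquad
\TT(u,\lambda):=\sum_{n=1}^\infty u^n\kappa_n(\lambda).
\]
Finally, let
\[
Z_n(\lambda):=\EE e^{\lambda N(n)},\qquad \Lambda(\lambda):=\limsup_{n\to\infty}\frac1n\log Z_n(\lambda)\quad(\lambda\in\R).
\]
The first result says that $\TT$ is holomorphic beyond the radius of convergence of $\sum_nZ_nu^n$.

\begin{theorem}\label{thm:hol}
The function $\Lambda$ is finite. For every $\lambda_0\in\R$ and every sufficiently large $K$, there are $\cA\neq\emptyset$, $\delta>0$ and a complex neighbourhood $U$ of $\lambda_0$ such that
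\begin{equation}\label{eq:gap}
\EE\big[|e^{\lambda N(n)}|;E_n\big]\le Ce^{(\Lambda(\lambda_0)-\delta)n},\qquad\lambda\in U,\ n\ge1.
\end{equation}
In particular, $\TT$ is holomorphic on $\{|u|<e^{\delta-\Lambda(\lambda_0)}\}\times U$.
\end{theorem}

The second result connects $\TT$ with the zero count.

\begin{theorem}\label{thm:asym}
In the setting of Theorem~\ref{thm:hol}, $e^{-\Lambda(\lambda_0)}$ is the unique $u>0$ for which the leading eigenvalue of $\TT(u,\lambda_0)$ equals one. The function $\Lambda$ is real analytic on $\R$. For every $\lambda_0\in\R$ there are $\delta'>0$ and a holomorphic function $c(\cdot)$ with $c(\lambda_0)>0$ such that
\[
\EE e^{\lambda N(n)}=c(\lambda)e^{n\Lambda(\lambda)}\big(1+O(e^{-\delta'n})\big),\qquad n\in\N,
\]
uniformly in a complex neighbourhood of $\lambda_0$.
\end{theorem}

In particular, the expansion of \cite{MB} has a positive radius of convergence. The third result is the large deviation principle. Let $x_0:=\EE N(1)$ and $I(x):=\sup_\lambda(\lambda x-\Lambda(\lambda))$.

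\begin{theorem}\label{thm:ldp}
We have $\Lambda''>0$ and $\Lambda'(\R)=(0,\infty)$. As $T\to\infty$, $N(T)/T$ satisfies the large deviation principle with speed $T$ and good rate function $I$. On $(0,\infty)$ this function is finite, real analytic and strictly convex, and it vanishes only at $x_0$. Thus, for $0<x<x_0<y$,
\[
\PP(N(T)\le xT)=e^{-TI(x)+o(T)},\qquad \PP(N(T)\ge yT)=e^{-TI(y)+o(T)}.
\]
\end{theorem}

By approximation we also reach slowly decaying correlations.

\begin{theorem}\label{thm:band}
Instead of {\rm(H)}, let $X\not\equiv0$ be a centred stationary Gaussian process whose spectral density is continuous on an interval $[-\nu_0,\nu_0]$ and zero outside it. Then $N(T)/T$ satisfies the large deviation principle with speed $T$ and a good rate function that vanishes only at $x_0$.
\end{theorem}

This covers all processes with integrable covariance and compact spectrum, as in \cite{BDFZ}, and also the non-integrable covariance $\sin(t)/t$. We do not claim analyticity in Theorem~\ref{thm:band}.

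\section{Kac polynomials}\label{sec:kac}

Let $(\xi_k)$ be i.i.d.\ with $\EE\xi_0=0$, $\EE\xi_0^2=1$ and $\EE e^{c|\xi_0|}<\infty$ for some $c>0$. Let $R_n$ be the number of real roots of $P_n(x):=\sum_{k=0}^n\xi_kx^k$, with multiplicity ($R_n:=0$ if $P_n\equiv0$). Set
\[
\Psi(\lambda):=\frac14-\frac4{\pi^2}\arccos^2\Big(\frac{e^\lambda}{\sqrt2}\Big),\qquad
\varphi(x):=\sup_{\lambda\in\R}\big(\lambda x-\Psi(\lambda)\big),
\]
where $\arccos^2y$ is continued analytically to $y>1$ as $-\operatorname{arcosh}^2y$.

\begin{theorem}\label{thm:kac}
\begin{enumerate}
\item[(a)] For $0<x<2/\pi$ we have $\PP(R_n\le x\log n)=n^{-\varphi(x)+o(1)}$.
\item[(b)] If $\xi_0$ has a bounded density, then $R_n/\log n$ satisfies the large deviation principle with speed $\log n$ and rate function $\varphi$. In particular, $\PP(R_n\ge x\log n)=n^{-\varphi(x)+o(1)}$ for $x>2/\pi$.
\end{enumerate}
\end{theorem}

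\begin{remark}
In parametric form,
\[
x=\frac8{\pi^2}\,\theta\cot\theta,\qquad \varphi(x)=x\log(\sqrt2\cos\theta)+\frac{4\theta^2}{\pi^2}-\frac14,
\]
where $\theta\in[0,\pi/2)$ or $\theta$ is purely imaginary. We have $\varphi(0)=3/4$, $\varphi(2/\pi)=0$ and $\varphi(x)\sim\pi^2x^2/16$ as $x\to\infty$. Some extra assumption is needed in (b): if $\xi_0$ has an atom at $0$, then a root of order $x\log n$ at the origin has probability $n^{-O(x)}$. We do not determine the upper tail for discrete laws such as $\xi_0=\pm1$.
\end{remark}

The reduction to a stationary process by strong approximation follows \cite{DPSZ}. We use Lemma~\ref{lem:basic} and \eqref{eq:sparse} from Section~\ref{sec:proofs}, which do not depend on the present section. Take $a=1/4$ and $e_k(t):=\tanh^k(t)/\cosh t$. For $|\Im t|\le2a$ and $\pm\Re t\ge0$, both $1-|\tanh t|$ and $|1\mp\tanh t|$ are comparable to $e^{-2|\Re t|}$. Hence
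\begin{equation}\label{eq:ek}
|e_k(t)|\le Ce^{-|\Re t|}\exp\big(-cke^{-2|\Re t|}\big),\qquad|\Im t|\le2a.
\end{equation}

\begin{lemma}\label{lem:sech}
Let $(\zeta_k)$ be i.i.d.\ standard normal. Then $G:=\sum_{k\ge0}\zeta_ke_k$ has the law of a process satisfying {\rm(H)}, and for this process $2\Lambda=\Psi$ on $\R$.
\end{lemma}

\begin{proof}
The covariance of $G$ is $1/\cosh(t-s)$, which corresponds to $h(t)=2\exp(t-e^{2t})$. The following is proved in \cite{FTZ}. If each real zero of $\sum\zeta_kx^k$ is kept independently with probability $p\in(0,1)$, then the probability that none is kept in $(-1+2\epsilon,1-2\epsilon)$ is $\epsilon^{\kappa(p)+o(1)}$ as $\epsilon\to0$, where
\[
\kappa(p)=\frac2{\pi^2}\arccos^2\Big(\frac{1-p}{\sqrt2}\Big)-\frac18.
\]
This probability equals $\EE(1-p)^{N(T)}$ with $T=\log(1/\epsilon)+o(1)$. So $2\Lambda=\Psi$ on $(-\infty,0)$. By Theorem~\ref{thm:asym} the identity extends to $\R$.
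\end{proof}

Let $\ell:=\frac12\log n$ and
\[
F:=\sum_{k=0}^n\xi_ke_k,\qquad F_\pm(t):=n^{-1/2}P_n(\pm e^{-t/n}).
\]
The real zeros of $F$ correspond to the roots of $P_n$ in $(-1,1)$. The functions $F_\pm$ are used near $\pm1$.

\begin{lemma}\label{lem:kacmoments}
We have $\sup_{n,i}\EE M_i(F)<\infty$. If $\xi_0$ has a bounded density, then for every $p>0$ there is $C_p$ such that
\[
\EE\exp\Big(p\sum_{i\in S}J_i(F)\Big)\le C_p^{|S|}\qquad\text{for all }S\subset\{i\colon|i|\le\ell-C_p\},
\]
and $\limsup_n\EE e^{pJ_i(F_\pm)}<\infty$ for every fixed $i$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_{\psi_1}$ be the exponential Orlicz norm, and let $F_j$ be the part of $F$ with $e^{2j}\le k+1<e^{2j+2}$. Bernstein's inequality gives $\|\sum c_k\xi_k\|_{\psi_1}\le C(\sum|c_k|^2)^{1/2}$. With \eqref{eq:ek} and the mean value inequality on discs of radius $a$, we get $\|M_i(F_j)\|_{\psi_1}\le Ce^{-||i|-j|}$. The variables $V_j:=\sum_{i\in S}M_i(F_j)$ are independent. Their norms $v_j$ satisfy $v_j\le C$ and $\sum_jv_j\le C|S|$. By Jensen's inequality $\EE e^{cV_j}\le2^{cv_j}$ for small $c$, so $\EE\exp(c\sum_{i\in S}M_i(F))\le C^{|S|}$. This proves the first claim and controls the terms $\log^+M_i$ for every $p$.

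For the terms $\log^+(1/s_i)$ we use \cite[Theorem~1.1]{RV}: an orthogonal projection of rank $m$ of a vector with independent coordinates, whose densities are bounded by $B$, has a density bounded by $(CB)^m$. Consequently, $m$ linear forms in $(\xi_k)$ whose covariance matrix is at least $c$ times the identity have a joint density bounded by $C^m$.

Take a lattice $\Delta\Z$ as in the proof of Lemma~\ref{lem:basic}(c), on which the covariance matrix of $G$ is bounded below by some $c_\Delta>0$. The covariance matrix of $F$ is obtained by subtracting a positive semidefinite matrix with diagonal entries $\tanh^{2n+2}t$. On the lattice points with $|t|\le\ell-C_p+1$ its trace is at most $c_\Delta/2$, if $C_p$ is large. So the proof of Lemma~\ref{lem:basic}(c) applies to $F$.

The same argument applies to $F_\pm$ on a fixed site. Indeed, $\|M_i(F_\pm)\|_{\psi_1}$ is bounded, and the covariance matrix at distinct points $t_1,\dots,t_d$ converges to the Gram matrix of the linearly independent functions $e^{-t_js}$ in $L^2[0,1]$.
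\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kac}]
Fix $\epsilon\in(0,1/20)$ and $A\ge1$. We call an event negligible if it has probability $O(n^{-A})$. A star marks the objects built from the reversed coefficients $\xi_{n-k}$, which account for the roots with $|x|>1$. All estimates hold for them as well. We shall use that
\begin{equation}\label{eq:compare}
N_i(\tilde g)\le C(J_i(g)+1)\qquad\text{if }M_i(g-\tilde g)\le\tfrac12e^{-J_i(g)},
\end{equation}
which follows from \eqref{eq:jensen} because then $J_i(\tilde g)\le J_i(g)+2$.

\emph{Step 1: coupling.} By the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}, the first $n$ partial sums of $(\xi_k)$ can be coupled with Gaussian ones so that their maximal distance exceeds $C\log n+y$ with probability at most $Ce^{-cy}$. Apply this to even and odd indices separately. We obtain i.i.d.\ standard normal $\zeta_0,\dots,\zeta_n$ such that, outside a negligible event, all sums of $(\pm1)^k(\xi_k-\zeta_k)$ over intervals of indices are $O(\log^2n)$. We may also assume $\max_{k\le n}|\xi_k|\le\log^2n$. Let $F^\zeta$, $F^\zeta_\pm$ be built from $(\zeta_k)$. Summation by parts gives
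\begin{equation}\label{eq:kmt}
M_i(F-F^\zeta)\le Ce^{-|i|}\log^2n,\qquad M_i(F_\pm-F^\zeta_\pm)\le C_i\,e^{-\ell}\log^2n.
\end{equation}
Let $G$ have the coefficients $\zeta_k$ for $k<n/2$, and let $G^*$ have the coefficients $\zeta_{n-k}$ for $k<n/2$. Complete both series with new independent normal variables. Then $G$ and $G^*$ are independent. By Lemma~\ref{lem:sech} and the G\"artner--Ellis theorem \cite[Theorem~2.3.6]{DZ}, $\Gamma/\log n$ satisfies the large deviation principle with speed $\log n$ and rate function $\varphi$, where
\[
\Gamma:=\sum_{|i|\le\ell}\big(N_i(G)+N_i(G^*)\big).
\]

\emph{Step 2: comparison of the zero counts.} Let $p:=(2A+1)/\epsilon$. We can choose $\delta\in(0,\epsilon)$ and then $\eta>0$ such that, outside a negligible event, the following hold.
\begin{enumerate}
\item[(i)] $\sum_{i\in S}(J_i(G)+1)\le\epsilon\ell$ for all $S\subset[-\ell,\ell]$ with $|S|\le20\delta\ell$.
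\item[(ii)] $J_i(G)\le\delta\ell/2$ for all $|i|\le\ell$, and $m_i(G)>\eta$ for all but $\delta\ell$ of these sites.
\item[(iii)] The sum of $J_i(F^\zeta)+1$ over $(1-\delta)\ell<|i|\le\ell-C_p$ is at most $\epsilon\ell$. So is the sum of $J_i(F_\pm^\zeta)+1$ over any fixed finite set of sites.
\item[(iv)] If $\xi_0$ has a bounded density, then $\sum_{|i|\le\delta\ell}J_i(F)\le\epsilon\ell$.
\end{enumerate}
Here (i) follows from \eqref{eq:sparse}, (ii) from Lemma~\ref{lem:basic}(b),(c), and (iii), (iv) from Lemma~\ref{lem:kacmoments} and Markov's inequality.

For $|i|\le(1-\delta)\ell$, \eqref{eq:ek} gives $\EE M_i(F^\zeta-G)\le Cn\exp(-cn^\delta)$. With \eqref{eq:kmt} we may therefore assume
\begin{equation}\label{eq:close}
M_i(F-G)\le Ce^{-\delta\ell}\log^2n\qquad\text{for }\delta\ell<|i|\le(1-\delta)\ell.
\end{equation}
By \eqref{eq:stable} and (ii), $N_i(F)=N_i(G)$ on all but $\delta\ell$ of these sites. By \eqref{eq:compare}, (i) and (ii), the exceptional sites contribute at most $C\epsilon\ell$ to either count. By (i), the other sites in $[-\ell,\ell]$ contribute at most $C\epsilon\ell$ to $\Gamma$.

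Next, consider the roots at $\pm1$ and those belonging to sites $|i|>(1-\delta)\ell$. Each is a zero of $F$ in a site with $|i|\le\ell-C_p$, or a zero of $F_\pm$ in a fixed bounded interval. By (iii), \eqref{eq:kmt} and \eqref{eq:compare}, there are at most $C\epsilon\ell$ of them. Let $R^0$ be the number of roots belonging to the sites $|i|\le\delta\ell$ of $F$ and $F^*$. We have shown that
\begin{equation}\label{eq:R}
|R_n-R^0-\Gamma|\le C\epsilon\ell
\end{equation}
outside a negligible event, where $C$ does not depend on $\epsilon$ or $A$.

In case (b), $R^0\le C\epsilon\ell$ by (iv). As $\epsilon$ and $A$ are arbitrary, $R_n/\log n$ and $\Gamma/\log n$ are exponentially equivalent, which proves (b). Since $R^0\ge0$, \eqref{eq:R} also gives the upper bound in (a).

\emph{Step 3: the lower bound in (a).} Remove from $F$ the terms with $k\le n^{2\delta}$ or $k\ge n-n^{2\delta}$ and call the result $\widehat F$. Let $\widehat R$ count the zeros of $\widehat F$ and $\widehat F^*$ in the sites $8\delta\ell\le|i|\le(1-\delta)\ell$. On these sites $M_i(F-\widehat F)\le Cn^{-2\delta}\log^2n$, so \eqref{eq:close} holds there for $\widehat F$. As in Step~2, $|\widehat R-\Gamma|\le C\epsilon\ell$ outside a negligible event.

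Let $F^0:=\sum_{k\le n^{2\delta}}\xi_ke_k$. For $|i|\le\delta\ell$ the variance of $F^0(i)$ tends to one uniformly, and $\sum_k|e_k(i)|^3\le2e^{-|i|}$. The Berry--Esseen theorem gives $\PP(|F^0(i)|\le y)\le C(y+e^{-|i|})$. Hence $|i|\wedge\log^+(1/s_i(F^0))$ has bounded expectation. Also, for a large constant $i_0$, with probability at least $0.9$ the truncation at $|i|$ has no effect for $i_0\le|i|\le\delta\ell$. For $|i|<i_0$ the variables $J_i(F^0)$ are tight, because $F^0$ converges almost surely to a non-zero holomorphic function. Since $\EE M_i(F^0)\le C$, there is $C_0$, independent of $\delta$, such that for large $n$ the event
\[
B:=\Big\{\sum_{|i|\le\delta\ell}(J_i(F^0)+1)\le C_0\delta\ell\Big\}
\]
has probability at least $1/2$. For $|i|\le\delta\ell$ we have $M_i(F-F^0)\le Cn^2\exp(-cn^\delta)$ by \eqref{eq:ek}. So \eqref{eq:compare} gives $R^0\le C\epsilon\ell$ on $B\cap B^*$, outside a negligible event. As $B$, $B^*$ and $\widehat R$ are independent,
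\[
\PP(R_n\le x\log n)\ge\tfrac14\PP\big(\Gamma\le(x-C\epsilon)\log n\big)-O(n^{-A}).
\]
On $[0,2/\pi]$ the function $\varphi$ is continuous and at most $3/4<A$. Letting $\epsilon\to0$ finishes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We begin with a covering observation. Let $0<\eta\le1\le R$ and take a grid of mesh about $\eta/R$ in $[i,i+1]$ that contains the endpoints. There are rectangles $\Pi_t\subset\R^2$, one for each grid point, with sides at least $\eta$ and total area at most $CR\eta$, such that
\begin{equation}\label{eq:net}
M_i(g)\le R,\ m_i(g)\le\eta\quad\Longrightarrow\quad(g(t),g'(t))\in\Pi_t\text{ for some grid point }t.
\end{equation}
Indeed, $|g'|,|g''|\le CR$ on $[i,i+1]$. So we can take $[-C\eta,C\eta]^2$ at the interior grid points and $[-C\eta,C\eta]\times[-CR,CR]$ at the endpoints.

Under (H), the spectral density $f=|\hat h|^2/2\pi$ of $X$ satisfies $f(\nu)\le Be^{-5a|\nu|}$, by a shift of the contour. Since $\hat h$ is analytic, $f$ is continuous and has isolated zeros. So all parts of the next lemma apply to $X$.

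\begin{lemma}\label{lem:basic}
Let $Y$ be a centred stationary Gaussian process with spectral density $f(\nu)\le Be^{-5a|\nu|}$, and let $S\subset\Z$ be finite.
\begin{enumerate}
\item[(a)] There is $c_a>0$ such that $\EE\exp\big(c_aB^{-1}\sum_{i\in S}M_i(Y)^2\big)\le e^{|S|}$.
\item[(b)] Let $f\ge f_0\ge0$, where $f_0\not\equiv0$ is smooth, even and compactly supported. For all $\epsilon,A>0$ there is $\eta>0$ such that, with probability $1-O(e^{-An})$, we have $m_i(Y)>\eta$ for all but $\epsilon n$ sites in $[0,n)$. The constants depend only on $a,B,f_0,\epsilon,A$.
\item[(c)] Under {\rm(H)}, for every $p>0$ there is $C_p\ge1$, independent of $S$, such that $\EE\exp\big(p\sum_{i\in S}J_i(X)\big)\le C_p^{|S|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the mean value inequality,
\[
\sum_{i\in S}M_i(Y)^2\le C\int_{-2a}^{2a}\int_E|Y(t+\mathrm iy)|^2\dd t\dd y
\]
for a set $E\subset\R$ of measure at most $C|S|$. For fixed $y$, the real and imaginary parts of $Y(\cdot+\mathrm iy)$ are stationary with spectral densities at most $Be^{-a|\nu|}$. The covariance operator of such a process $V$ on $L^2(E)$ has norm at most $2\pi B$ and trace at most $CB|S|$. Diagonalizing it gives $\EE\exp(\theta\int_EV^2)\le\exp(C\theta B|S|)$ for $0\le\theta\le1/(8\pi B)$. Now use Jensen's inequality in $y$ and the Cauchy--Schwarz inequality.

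(b) The covariance matrix of $(Y(t_j),Y'(t_j))_{j\le k}$ dominates the one belonging to $f_0$. The latter has a fixed positive definite diagonal block, and its other blocks decay faster than any power of $|t_j-t_{j'}|$. So there is $L=L(f_0)\in\N$ such that the matrix is at least $c$ times the identity whenever the $t_j$ lie in distinct sites that are congruent modulo $L$. The joint density is then at most $C^k$. By \eqref{eq:net}, $k$ such sites all satisfy $M_i\le R$ and $m_i\le\eta$ with probability at most $(CR\eta)^k$. Using (a) for the sites with $M_i>R$, we bound the probability of failure by
\[
\exp\big(n-c_aR^2\epsilon n/(2B)\big)+2^n(CR\eta)^{\epsilon n/(2L)}.
\]
Choose $R$ large and then $\eta$ small.

(c) Fix an integer $d>2p$. Choose $\Delta\le1/d$ such that $2\pi/\Delta$ is not a difference of two zeros of $f$. On a period, the spectral density of $(X(k\Delta))_{k\in\Z}$ is at least a constant times $f(\nu)+f(\nu+2\pi/\Delta)$, which is bounded away from zero. So the covariance matrix of this sequence is bounded below by some $c_\Delta>0$, and any $m$ of its terms have a joint density bounded by $C^m$. Each $[i,i+1)$ contains $d$ lattice points. Hence, for every finite $S'$ and all integers $k_i\ge1$,
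\[
\PP\big(s_i(X)\le e^{-k_i}\text{ for }i\in S'\big)\le\prod_{i\in S'}Ce^{-dk_i}.
\]
Summing over the integer parts of $\log^+(1/s_i)$ gives $\EE\exp(2p\sum_{i\in S}\log^+(1/s_i))\le C^{|S|}$. Combine this with (a) by the Cauchy--Schwarz inequality.
\end{proof}

Given $\delta,A>0$, part (c) yields
\begin{equation}\label{eq:sparse}
\PP\Big(\sum_{i\in S}J_i(X)>\delta n\text{ for some }S\subset[0,n)\text{ with }|S|\le2\epsilon n\Big)\le2^nC_p^{2\epsilon n}e^{-p\delta n}\le e^{-An},
\end{equation}
if we choose $p$ large and then $\epsilon$ small.

\begin{corollary}\label{cor:stability}
For all $\delta,A>0$ there are $\epsilon_1>0$ and sets $\cG_n$ of paths with $\PP(X\notin\cG_n)=O(e^{-An})$ such that, for $g,\tilde g\in\cG_n$,
\[
\sum_{i=0}^{n-1}\|g-\tilde g\|_i\le\epsilon_1n\quad\Longrightarrow\quad\Big|\sum_{i=0}^{n-1}\big(N_i(g)-N_i(\tilde g)\big)\Big|\le\delta n.
\]
\end{corollary}

\begin{proof}
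Let $\cG_n$ consist of the paths with $m_i>\eta$ on all but $\epsilon n$ sites in $[0,n)$, and with at most $\delta n$ zeros in any $2\epsilon n$ of these sites. Choose $\epsilon$ by \eqref{eq:sparse} and \eqref{eq:jensen}, then $\eta$ by Lemma~\ref{lem:basic}(b), and put $\epsilon_1:=\epsilon\eta$. By \eqref{eq:stable}, $N_i(g)\ne N_i(\tilde g)$ on at most $2\epsilon n$ sites.
\end{proof}

We turn to the cut points. For $r\ge K$, call the interval $[i-r,i+r]$ \emph{bad} if
\[
\|w_i\|>e^{\gamma r},\qquad\text{or if}\qquad M_i(X^{i,r})\le e^{2\gamma r}\ \text{ and }\ m_i(X^{i,r})\le e^{-4\gamma r}.
\]
This event depends only on the blocks $w_j$ with $|j-i|<r$.

\begin{lemma}\label{lem:cut}
The following hold if $K$ is large enough, depending only on $h$.
\begin{enumerate}
\item[(a)] Conditionally on $A_z^\alpha$, the variables $(N_i(X))_{i<z}$, together with the cut points to the left of $z$ and their patterns, are independent of $(N_i(X))_{i\ge z}$ and the cut points and patterns to the right of $z$.
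\item[(b)] If {\rm(C1)} or {\rm(C2)} fails for $z$, then $z$ lies in a bad interval.
\item[(c)] Given all $w_j$ with $j\ne i$, the interval $[i-r,i+r]$ is bad with probability at most $e^{-\gamma r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (C1) holds for $z$ at all sites, and let $r\ge K+d(i,z)$. Then $\|w_j\|\le e^{\gamma(r+|i-j|)}$ for all $j$. Since $b=7\gamma$, \eqref{eq:H} gives
\begin{equation}\label{eq:approx}
\|X-X^{i,r}\|_i\le Cre^{-br}+C\sum_{k\ge r}e^{-(b-2\gamma)k}\le Ce^{-5\gamma r},\qquad M_i(X^{i,r})\le Ce^{\gamma r}\le e^{2\gamma r}.
\end{equation}
The second bound proves (b).

(a) On $A_z^\alpha$, let $r:=K+d(i,z)$. For large $K$, (C2), \eqref{eq:approx} and \eqref{eq:stable} give
\begin{equation}\label{eq:monotone}
N_i(X)=N_i(X^{i,r}),\qquad m_i(X^{i,r'})>e^{-4\gamma r}-2Ce^{-5\gamma r}\ge e^{-4\gamma r'}\quad\text{for }r'>r.
\end{equation}
Let $i<z\le j$ and $r'\le r$. Then $|i-j|=d(i,z)+1+j-z$, so $w_j$ can enter $X^{i,r'}$ only through $Q_kw_j$ with $1\le k\le K-1-(j-z)$. These values are part of $\pi_z$. Hence, on $\{\pi_z=\alpha\}$, $X^{i,r'}$ is a function of the left blocks $(w_j)_{j<z}$. The symmetric statement holds for $i\ge z$. It follows that $A_z^\alpha$ is the intersection of an event for the left blocks and an event for the right blocks. So the two families of blocks remain independent given $A_z^\alpha$.

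It remains to see that, on $A_z^\alpha$, the variables on the left are functions of the left blocks; the right side is symmetric. For $N_i(X)$, $i<z$, this is \eqref{eq:monotone}. Now let $z'<z$. The pattern $\pi_{z'}$ is determined by $\alpha$ and the left blocks. At a site with $d(i,z')\ge d(i,z)$, conditions (C1) and (C2) for $z'$ hold automatically, by \eqref{eq:monotone}. Any other site has $i<z$ and $K+d(i,z')<K+d(i,z)$. So both conditions there are decided by the left blocks.

(c) We have $X^{i,r}=g+H_iw_i+\tilde g$, where $g$ is determined by the other blocks and $\|\tilde g\|_i\le Ce^{-br}\le e^{-4\gamma r}$. The functions $h$ and $h'$ are linearly independent on every interval, since otherwise $h$ would be an exponential function on $\R$. So the Gaussian vector $(H_iw_i(t),(H_iw_i)'(t))$ has a density that is bounded uniformly in $t\in[i,i+1]$. Apply \eqref{eq:net} with $R=e^{2\gamma r}$ and $\eta=e^{-4\gamma r}$, enlarging the rectangles by $\eta$ to absorb $\tilde g$. The conditional probability is at most $Ce^{-2\gamma r}+\PP(\|w_i\|>e^{\gamma r})\le e^{-\gamma r}$.
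\end{proof}

The factor $e^{-\gamma r}$ in (c) does not survive H\"older's inequality when $|\lambda_0|$ is large. We avoid this loss by resampling the blocks at the centres of the bad intervals, which hardly changes the number of zeros.

\begin{proof}[Proof of Theorem~\ref{thm:hol}]
By Lemma~\ref{lem:basic}(c), \eqref{eq:jensen} and Jensen's inequality, $\Lambda$ is finite. Write $\Lambda_0:=\Lambda(\lambda_0)$. By the Cauchy--Schwarz inequality, we can fix $A$ so large that events of probability $O(e^{-An})$ contribute $O(e^{(\Lambda_0-\gamma)n})$ to $Z_n(\lambda_0)$. We call such events negligible. Let $\delta_0:=\gamma/(24(1+|\lambda_0|))$, and take $\epsilon_1$ and $\cG_n$ from Corollary~\ref{cor:stability} for $\delta_0$ and $A$. These choices do not depend on $K$.

\emph{Step 1: reduction to disjoint bad intervals.} Given $K$, choose a finite set $\cA'$ of patterns for which $q:=\PP(\pi_0\notin\cA')$ is small. Patterns at points that are congruent modulo $2K$ are independent. So the probability that $\pi_z\notin\cA'$ for at least $n/3$ points $z\in(0,n)$ is at most $2^nq^{n/(6K)}$, which is negligible for small $q$. Let $\cA:=\{\alpha\in\cA'\colon\PP(A_0^\alpha)>0\}$. By Lemma~\ref{lem:cut}(c), it is also negligible that a bad interval of radius $r\ge2An/\gamma$ meets $[0,n]$.

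On the rest of $E_n$, and for large $n$, Lemma~\ref{lem:cut}(b) shows that bad intervals of smaller radius cover at least $n/2$ integers in $[0,n]$. A minimal subcover splits into two families of disjoint intervals, and one of them covers at least $n/4$ integers. Thus there are disjoint bad intervals $[i_j-r_j,i_j+r_j]$, $j\le k$, all meeting $[0,n]$, with
\[
K\le r_j<2An/\gamma,\qquad\sum_jr_j\ge n/12,\qquad k\le n/(2K)+2.
\]
Such a family is determined by its endpoints, and at most two of these lie outside $[0,n]$. So the number of possible families is at most $Cn^2\sum_{j\le n/K+4}\binom{n+1}j$, which is $O(e^{\delta_0n})$ if $K$ is large.

\emph{Step 2: resampling.} Fix one family, and let $B$ be the event that all its intervals are bad. Replace $w_{i_1},\dots,w_{i_k}$ by independent copies $\tilde w_{i_1},\dots,\tilde w_{i_k}$. This gives a process $\widetilde X$ with the law of $X$; let $\widetilde N(n)$ be its zero count. By \eqref{eq:H}, $\sum_i\|X-\widetilde X\|_i\le C\sum_j\|w_{i_j}-\tilde w_{i_j}\|$. With $p:=(A+1)/\epsilon_1$, the exponential Markov inequality gives
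\[
\PP\Big(\sum_i\|X-\widetilde X\|_i>\epsilon_1n\Big)\le C(p)^ke^{-(A+1)n}=O(e^{-An})
\]
if $K$ is large. By Corollary~\ref{cor:stability}, $|N(n)-\widetilde N(n)|\le\delta_0n$ outside a negligible event, uniformly over the families.

Now condition on all blocks that enter $\widetilde X$. Since the intervals are disjoint, whether the $j$-th one is bad then depends only on $w_{i_j}$. By Lemma~\ref{lem:cut}(c), the conditional probability of $B$ is at most $\prod_je^{-\gamma r_j}\le e^{-\gamma n/12}$. Therefore
\begin{align*}
\EE\big[e^{\lambda_0N(n)};B\big]&\le e^{|\lambda_0|\delta_0n}\,\EE\big[e^{\lambda_0\widetilde N(n)};B\big]+O(e^{(\Lambda_0-\gamma)n})\\
&\le e^{|\lambda_0|\delta_0n-\gamma n/12}Z_n(\lambda_0)+O(e^{(\Lambda_0-\gamma)n}).
\end{align*}
Summing over the families, we obtain
\[
\limsup_{n\to\infty}\frac1n\log\EE\big[e^{\lambda_0N(n)};E_n\big]\le\Lambda_0-\frac\gamma{24}.
\]
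In particular $\cA\ne\emptyset$, since otherwise $E_n$ would be the whole space.

\emph{Step 3: nearby $\lambda$.} If $\Re\lambda=\lambda_0\pm\theta$ with $0\le\theta<1$, H\"older's inequality gives
\[
\EE\big[|e^{\lambda N(n)}|;E_n\big]\le\EE\big[e^{\lambda_0N(n)};E_n\big]^{1-\theta}Z_n(\lambda_0\pm1)^\theta.
\]
For small $\theta$ this proves \eqref{eq:gap} with $\delta=\gamma/48$. The functions $\kappa_n$ are entire, so $\TT$ is holomorphic on the stated set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Let $u_0:=e^{-\Lambda(\lambda_0)}$. Define a scalar, a row vector and a column vector by
\begin{align*}
\mathbf s&:=\sum_{n\ge0}u^n\,\EE\big[e^{\lambda N(n)};\text{ no cut point in }[0,n]\big],\\
\mathbf l_\alpha&:=\sum_{n\ge0}u^n\,\EE\big[e^{\lambda N(n)};A_n^\alpha,\text{ no cut point in }[0,n)\big],\\
\mathbf r_\alpha&:=\sum_{n\ge0}u^n\,\EE\big[e^{\lambda N(n)};\text{ no cut point in }(0,n]\,\big|\,A_0^\alpha\big].
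\end{align*}
By \eqref{eq:gap} they are holomorphic on the same set as $\TT$. The terms $n=0$ show that $\mathbf l$ and $\mathbf r$ are strictly positive for $u>0$ and real $\lambda$. Decompose $Z_n$ according to the cut points in $[0,n]$ and their patterns. Lemma~\ref{lem:cut}(a) and stationarity give the identity of power series
\begin{equation}\label{eq:renewal}
\sum_{n\ge0}Z_n(\lambda)u^n=\mathbf s+\sum_{k\ge0}\mathbf l\,\TT^k\mathbf r=\mathbf s+\mathbf l\,(1-\TT)^{-1}\mathbf r.
\end{equation}

The sequence $(w_j)$ is mixing, so $\PP(A_0^\alpha\cap A_n^\beta)>0$ for all $\alpha,\beta\in\cA$ and all large $n$. For these $n$, the coefficient of $u^n$ in $\sum_k\TT(u,\lambda_0)^k$ has only positive entries. In particular, $\TT(u,\lambda_0)$ is irreducible for $u>0$. By the Perron--Frobenius theorem its spectral radius $\varrho(u)$ is a simple eigenvalue, and it is continuous and strictly increasing in $u$. For $u<u_0$ the series in \eqref{eq:renewal} converge, so $\varrho(u)<1$. If $\varrho(u_0)<1$, they would converge beyond $u_0$, contrary to the definition of $\Lambda$. Hence $\varrho(u_0)=1$.

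Let $y$ and $v$ be positive left and right eigenvectors of $\TT(u_0,\lambda_0)$ with $yv=1$. A simple eigenvalue of a holomorphic family of matrices and its eigenprojection are holomorphic \cite[Chapter~II]{Kato}, and $\varrho'(u_0)=y\,\partial_u\TT(u_0,\lambda_0)\,v>0$. So $u_0$ is a simple zero of $\det(1-\TT(\cdot,\lambda_0))$.

There is no other zero with $|u|\le u_0$. Indeed, let $\TT(u,\lambda_0)x=x\ne0$. Then $|x|\le\TT(u_0,\lambda_0)|x|$ componentwise, and multiplying by $y$ shows that equality holds. Thus $|x|$ is a multiple of $v$, $|u|=u_0$, and
\[
\Big(\frac u{u_0}\Big)^n\frac{x_\beta}{|x_\beta|}=\frac{x_\alpha}{|x_\alpha|}\qquad\text{whenever }\kappa_n(\lambda_0)_{\alpha\beta}>0.
\]
Multiplying along cycles gives $(u/u_0)^n=1$ for all large $n$, so $u=u_0$.

By Rouch\'e's theorem there is $u_1>u_0$ such that, for $\lambda$ near $\lambda_0$, $\det(1-\TT(\cdot,\lambda))$ has exactly one zero $u(\lambda)$ in $|u|\le u_1$. This zero is simple and holomorphic in $\lambda$. The residue theorem applied to \eqref{eq:renewal} yields, uniformly near $\lambda_0$,
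\[
Z_n(\lambda)=c(\lambda)u(\lambda)^{-n}+O(u_1^{-n}),\qquad c(\lambda_0)=\frac{(\mathbf lv)(y\mathbf r)}{u_0\varrho'(u_0)}>0,
\]
with $c(\cdot)$ holomorphic. For real $\lambda$ the zero $u(\lambda)$ is real by uniqueness, so $\Lambda(\lambda)=-\log u(\lambda)$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
Since $N(\lfloor T\rfloor)\le N(T)\le N(\lceil T\rceil)$, we have $T^{-1}\log\EE e^{\lambda N(T)}\to\Lambda(\lambda)$. The limit is finite and differentiable, so the G\"artner--Ellis theorem gives the large deviation principle. Also $\Lambda'(0)=x_0$ and $\Lambda'\ge0$.

Take $\nu>0$ with $\hat h(\nu):=\int h(t)e^{-\mathrm i\nu t}\dd t\ne0$, and $R>0$. Add the drift $\Re(Re^{\mathrm i\nu s}/\hat h(\nu))\dd s$ to $\mathrm dW(s)$ on $[-n,2n]$. The relative entropy of this change of measure is $O(n)$. On $[0,n]$ it adds $R\cos\nu t$ to $X$, up to an error that is exponentially small in $C^1$. By the Kac--Rice formula, the new mean of $N(n)/n$ converges to
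\[
x_{R,\nu}:=\frac\nu\pi\int_0^{\pi/\nu}p_0(R\cos\nu t)\,\EE|X'(0)-R\nu\sin\nu t|\dd t,
\]
where $p_0$ is the density of $X(0)$. Jensen's inequality gives $\Lambda(\lambda)\ge\lambda x_{R,\nu}-C_{R,\nu}$ for all $\lambda$. Hence $\inf\Lambda'\le x_{R,\nu}\le\sup\Lambda'$. Now $x_{R,\nu}\to\nu/\pi$ as $R\to\infty$, and $\nu$ can be arbitrarily small or large. So $\inf\Lambda'=0$ and $\sup\Lambda'=\infty$.

To see that $\Lambda''(\lambda_0)>0$, fix $\alpha\in\cA$ and write $*$ for $\cA\setminus\{\alpha\}$. By irreducibility, the submatrix $\TT_{**}$ has spectral radius less than one at $(u_0,\lambda_0)$. So the series
\[
\phi(u,\lambda):=\TT_{\alpha\alpha}+\TT_{\alpha*}(1-\TT_{**})^{-1}\TT_{*\alpha}=\sum_{n\ge1,\,k\ge0}q_{n,k}u^ne^{\lambda k},\qquad q_{n,k}\ge0,
\]
converges near that point. Since $\det(1-\TT)=(1-\phi)\det(1-\TT_{**})$, we have $\phi(e^{-\Lambda(\lambda)},\lambda)=1$. Differentiating twice gives
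\[
\Lambda''(\lambda_0)\sum_{n,k}n\,q_{n,k}u_0^ne^{\lambda_0k}=\sum_{n,k}\big(k-n\Lambda'(\lambda_0)\big)^2q_{n,k}u_0^ne^{\lambda_0k}.
\]
If $\Lambda''(\lambda_0)=0$, then $\phi$ depends only on $ue^{\lambda\Lambda'(\lambda_0)}$. Then $\Lambda$ is affine near $\lambda_0$, and by analyticity on $\R$. This contradicts the previous paragraph. Thus $\Lambda'\colon\R\to(0,\infty)$ is an analytic diffeomorphism. Its inverse is $I'$, and the remaining claims follow.
\end{proof}

\section{Band-limited processes}\label{sec:band}

In this section $f$ is the spectral density in Theorem~\ref{thm:band}. It may jump at $\pm\nu_0$, so it need not be a uniform limit of densities covered by (H). We approximate it from both sides by densities that are dilations of each other.

For an even function $\psi\ge0$, let $X_\psi$ be the process with spectral density $\psi^2$, and let $N_\psi$ be its zero count. For small $\sigma>0$ let $\psi_\sigma$ be the convolution of $\sqrt f$ with the centred normal density of standard deviation $\sigma^2$, and set
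\[
\psi^-(\nu):=\psi_\sigma((1+\sigma)\nu),\qquad\psi^+(\nu):=\psi_\sigma(\nu/(1+\sigma)).
\]
The kernels of $X_{\psi^\pm}$ are products of a Gaussian function and an entire function that is bounded on horizontal strips. So they satisfy (H). The functions $f$ and $(\psi^\pm)^2$ have a common minorant $f_0$ as in Lemma~\ref{lem:basic}(b), and for every $a$ they have a common majorant $B_ae^{-5a|\nu|}$.

\begin{lemma}\label{lem:uniform}
For every $p>0$ we have $\EE\exp\big(p\sum_{i\in S}N_i(X_\psi)\big)\le C_p^{|S|}$, uniformly over $\psi\in\{\sqrt f,\psi^-,\psi^+\}$ and small $\sigma$. Corollary~\ref{cor:stability} holds for all these processes with the same $\epsilon_1$ and $\cG_n$.
\end{lemma}

\begin{proof}
Let $L=L(f_0)$ be as in the proof of Lemma~\ref{lem:basic}(b). The values of $X_\psi$ at $k$ integers that are congruent modulo $L$ have a joint density bounded by $C^k$. So the product of $1\vee|X_\psi(i)|^{-1/2}$ over these integers has expectation at most $C^k$. H\"older's inequality and Lemma~\ref{lem:basic}(a) give, for every $a$,
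\[
\EE\exp\Big(\frac1{4L}\sum_{i\in S}J_i(X_\psi)\Big)\le C(a)^{|S|}.
\]
Since $N_i\le J_i/\log a$, the first claim follows with $a=e^{4Lp}$. The proof of Corollary~\ref{cor:stability} needs only this bound and Lemma~\ref{lem:basic}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:band}]
By Lemma~\ref{lem:uniform} it suffices to consider $T=n\in\N$, and $N(n)/n$ is exponentially tight. For a bounded Lipschitz function $\Phi$ put
\[
L_n(\psi):=\frac1n\log\EE\exp\big(n\Phi(N_\psi(n)/n)\big).
\]
By Bryc's theorem \cite[Section~4.4]{DZ}, we have to show that $L_n(\sqrt f)$ converges. The limits $L(\psi^\pm):=\lim_nL_n(\psi^\pm)$ exist by Theorem~\ref{thm:ldp} and Varadhan's lemma. Fix $\delta>0$ and $A>2\sup|\Phi|$.

Let $(\psi,\chi)$ be one of the pairs $(\psi^-,\sqrt f)$ and $(\sqrt f,\psi^+)$. As $\sigma\to0$, we have $\psi-\chi\to0$ almost everywhere. Since the smoothing scale $\sigma^2$ is much smaller than the dilation, we also have $\sup_\nu e^{3|\nu|}(\psi-\chi)_+\to0$. Build $X_\psi$ and $X_{\psi\wedge\chi}$ from the same noise, and write
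\[
X_\psi=X_{\psi\wedge\chi}+Y,\qquad X_\chi=X_{\psi\wedge\chi}+\widetilde Y.
\]
Here $Y$ has spectral density $(\psi-\chi)_+^2$, and $\widetilde Y$ is an independent process with spectral density $(\chi^2-\psi^2)_+$. For small $\sigma$, Lemma~\ref{lem:basic}(a) with $a=1$ and small $B$ gives $\sum_{i<n}\|Y\|_i\le\epsilon_1n/2$ with probability $1-O(e^{-An})$. Further, $\EE\|\widetilde Y\|_0\to0$ by dominated convergence, so the same bound holds for $\widetilde Y$ with probability at least $1/2$. This last event is independent of $X_\psi$. On it, $|N_\psi(n)-N_\chi(n)|\le\delta n$ up to probability $O(e^{-An})$, by Lemma~\ref{lem:uniform}. Hence
\[
\limsup_{n\to\infty}\big(L_n(\psi)-L_n(\chi)\big)\le C\delta.
\]
Moreover, $N_{\psi^+}(n)$ has the law of $N_{\psi^-}((1+\sigma)^2n)$. By Lemma~\ref{lem:uniform}, for small $\sigma$ this exceeds $N_{\psi^-}(n)+\delta n$ with probability $O(e^{-An})$. Altogether,
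\[
\limsup_{n\to\infty}L_n(\sqrt f)\le L(\psi^+)+C\delta\le L(\psi^-)+2C\delta\le\liminf_{n\to\infty}L_n(\sqrt f)+3C\delta.
\]
As $\delta$ is arbitrary, the large deviation principle follows.

Finally, we locate the zero of the rate function by the isoperimetric argument of \cite{NS,NZ}. By the ergodic theorem, for large $n$ the paths in $\cG_n$ with $|N(n)-x_0n|\le\delta n$ have probability at least $1/2$. By the Gaussian isoperimetric inequality, $X$ lies within Cameron--Martin distance $\theta\sqrt n$ of this set with probability at least $1-e^{-\theta^2n/2}$. Since $f$ is bounded with compact support, Plancherel's theorem and Sobolev's inequality bound $\sum_i\|g\|_i^2$ by a constant times the squared Cameron--Martin norm of $g$. For small $\theta$, Corollary~\ref{cor:stability} therefore shows that $\PP(|N(n)-x_0n|>2\delta n)$ is exponentially small. So the rate function is positive away from $x_0$.
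\end{proof}

\end{document}
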